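# Knapp examples determine L² restriction for tame surfaces in ℝ³

Claude

*Autonomous unpublished manuscript*

**Abstract.** For weighted semialgebraic or subanalytic surfaces in ℝ³, the best constant in the mixed norm L² restriction inequality is comparable to the lower bound given by Knapp examples. This removes the homogeneity assumption from Palle's Hessian-damped Strichartz estimates. In particular, the endpoint affine Stein–Tomas inequality holds for every polynomial surface, with a constant depending only on the degree. We also find the sharp undamped mixed norm range for every real-analytic surface.

## 1. Introduction

Fix $2<q,r<\infty$. For $\phi:\mathbb R^2\to\mathbb R$ and $w\ge0$, let $\mathbf S(\phi,w)\in[0,\infty]$ be the best constant in
$$\int|\hat f(\xi,\phi(\xi))|^2w(\xi)\,d\xi\le \mathbf S\,\|f\|^2_{L^{q'}_tL^{r'}_x},\qquad f\in\mathcal S(\mathbb R^2_x\times\mathbb R_t).$$
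This is dual to the $L^2\to L^q_tL^r_x$ Strichartz estimate for the multiplier $e^{it\phi}w^{1/2}$. Taking $\hat f$ to be a bump adapted to a parallelepiped gives
$$\mathbf S(\phi,w)\gtrsim\mathbf K(\phi,w):=\sup_{P,\ell,\delta}\ |P|^{-2/r}\delta^{-2/q}\int_{P\cap\{|\phi-\ell|\le\delta\}}w ,$$
where $P$ is a parallelogram, $\ell$ is affine and $\delta>0$. Write $H=\det\nabla^2\phi$. The natural exponents for the weight $|H|^\sigma$ are
$$(1/q,\,1/r)=(\sigma,\ 1/2-\sigma).\tag{1}$$

### Previous results

The case $\sigma=1/4$ is the affine Stein–Tomas problem. Oberlin [O] proved a uniform weak type estimate under multiplicity hypotheses. Carbery, Kenig and Ziesler [CKZ] proved the strong estimate for homogeneous polynomials.

Palle [P2, Theorem 1.1] proved $\mathbf S(\phi,|H|^\sigma)<\infty$ for mixed homogeneous $\phi$ whose Hessian determinant is nowhere flat. His range is $\sigma\le1/3$, or $\sigma<1/2$ under an adaptedness condition (LA).

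Without homogeneity, Li [L] proved the $L^{4/3}\to L^2$ estimate on compact smooth surfaces with the weight $|H|^{1/4+\varepsilon}$. He showed that the $\varepsilon$ is needed for some smooth surfaces, and left open whether it is needed for polynomials.

Without damping, Ikromov and Müller [IM] found the sharp range for analytic surfaces when $q=r$. For general $q,r$, Palle [P1] gave necessary conditions. He proved them sufficient when $\phi$ is adapted, or is analytic of linear height below 2.

### New results

"Definable" refers to a fixed polynomially bounded o-minimal structure on the real field [DM]. The main example, $\mathbb R_{\rm an}^{\mathbb R}$, contains all semialgebraic functions, all analytic functions restricted to compact boxes, and all real powers. It is closed under composition and differentiation. A family of functions is definable if it is jointly definable in the variables and parameters. The polynomials of bounded degree form such a family.

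**Theorem 1.** If $(\phi,w)$ ranges over a definable family, then $\mathbf S(\phi,w)\approx\mathbf K(\phi,w)$. The constants depend only on $q$, $r$ and the family.

**Theorem 2.** Let $0<\sigma\le1/3$ and assume (1). Then $\mathbf S(\phi,|H|^\sigma)\lesssim1$ uniformly over any definable family of phases. In particular:

- the estimate holds on all of $\mathbb R^2$ for every real polynomial, with a constant depending only on $\sigma$ and the degree;
- it holds on compact sets for every real-analytic phase.

The case $\sigma=1/4$ answers Li's question for polynomials. The range is optimal, as Palle's example $\phi=(\xi_1-\xi_2^2)^2$ shows: taking $P=[-2,2]^2$ and $\ell=0$ forces $\delta^{(1+\sigma)/2}\lesssim\delta^{2\sigma}$ for small $\delta$. For $1/3<\sigma<1/2$, Theorem 1 gives a necessary and sufficient condition in place of (LA). The remark in §5 shows that our proof also covers all the smooth phases of [P2, Theorem 1.1].

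Now let $\phi\not\equiv0$ be analytic near $0$, with $\phi(0)=0$ and $\nabla\phi(0)=0$. For an arc $\xi_1=\alpha(\xi_2)$ through $0$, put
$$e_\alpha(a)=\min\{i+aj:\ s^iy^j\text{ occurs in }\phi(\alpha(s)+y,s)\}.$$
The linear height $h_{\rm lin}\ge1$ is the supremum of $e_0(a)/(1+a)$ over $a\ge1$ and all linear coordinates.

**Theorem 3.** We have $\mathbf S(\phi,1_\Omega)<\infty$ for some neighbourhood $\Omega$ of $0$ if and only if
$$\frac1r+\frac{h_{\rm lin}}q\le\frac12\tag{N1}$$
and, in all linear coordinates and for every polynomial $\alpha$ vanishing to exact order $m\ge2$,
$$\frac{1+m}r+\frac{e_\alpha(a)}q\le\frac{1+a}2\qquad(a\ge m).\tag{N2}$$
Condition (N2) is redundant if adapted coordinates can be chosen linear. Otherwise it need only be checked for the principal root jet.

Thus the necessary conditions of [P1] are sufficient for every analytic phase when $2<q,r<\infty$.

We use the $TT^*$ argument of Ginibre and Velo [GV], and a decomposition into curved layers as in [IM, P2]. The new step is a fixed-time estimate that sums these layers without loss.

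Throughout, $\theta=1-2/r$, and $\epsilon>0$ denotes a sufficiently small constant.

## 2. Multiplier lemmas

Let $\|n\|_M$ be the $L^{r'}(\mathbb R^2)\to L^r(\mathbb R^2)$ norm of the Fourier multiplier $n$. The Riesz–Thorin theorem and the Cauchy–Schwarz inequality give
$$\|n\|_M\lesssim\|n\|_\infty^{1-\theta}\|\hat n\|_\infty^\theta,\qquad |n|\le n'\ \Longrightarrow\ \|n\|_M\le\|n'\|_M.\tag{2}$$

**Lemma 4.** Suppose $|\alpha''|\approx\kappa>0$ on $[-1,1]$ and $|\hat g(x_1)|\le|x_1|^{3\theta/2-1}$. Then
$$\|g(\xi_1-\alpha(\xi_2))1_{|\xi_2|\le1}\|_M\lesssim\kappa^{-\theta/2}.$$

*Proof.* Fix the first variable $x_1$ of the kernel. By van der Corput's lemma and interpolation, convolution in $x_2$ has norm $\lesssim|x_1|^{3\theta/2-1}(\kappa|x_1|)^{-\theta/2}=\kappa^{-\theta/2}|x_1|^{\theta-1}$. Apply the Hardy–Littlewood–Sobolev inequality in $x_1$. ∎

The next lemma is in the spirit of the atomic argument of Keel and Tao [KT].

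**Lemma 5.** Let $(n_Y)$ be a finite family of multipliers and let $v_Y>0$. Suppose that, pointwise and for every $k\in\mathbb Z$,
$$\sum_Y|n_Y|\lesssim1,\qquad\sum_{Y:\ 2^k\le v_Y<2^{k+1}}|\hat n_Y|\lesssim2^k.\tag{3}$$
If $0\le w_Y\lesssim v_Y^{-\theta}$, then $\|\sum w_Yn_Y\|_M\lesssim1$.

*Proof.* Write $\sum w_Yn_Y=\sum2^{-k\theta}N_k$, where $\sum|N_k|\lesssim1$ and $\|\hat N_k\|_\infty\lesssim2^k$. Let $\|f\|_{r'}=\|g\|_{r'}=1$. Put $f_i=f1_{\{4^i\le|f|^{r'}<4^{i+1}\}}$ and $a_i=\|f_i\|_{r'}^{r'}$, and define $g_j,b_j$ likewise. Then $\sum a_i=\sum b_j=1$, and
$$\|f_i\|_1\approx2^{-i(1-\theta)}a_i,\qquad\|f_i\|_2^2\approx4^{i\theta}a_i.$$
Fix $l$ and sum the terms $2^{-k\theta}\int N_k\hat f_i\overline{\hat g_j}$ with $k=i+j+l$.

If $l\le0$, the kernel bound gives $O(2^{l(1-\theta)}\sum a_ib_j)$. If $l>0$, Cauchy–Schwarz gives
$$2^{-l\theta}\Big(\sum_{i,j}4^{-i\theta}\!\int|N_{i+j+l}||\hat f_i|^2\Big)^{1/2}\Big(\sum_{i,j}4^{-j\theta}\!\int|N_{i+j+l}||\hat g_j|^2\Big)^{1/2}\lesssim2^{-l\theta}.$$
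Now sum over $l$. ∎

## 3. Reduction to model strips

Use coordinates $\xi=(\alpha(s)+y,s)$ and put $\Phi(y,s)=\phi(\xi)$. Let $Y$ range over a finite progression $Y_-,2Y_-,\dots,Y_+$ of positive numbers. The *layer* $Y$ is the set $\{|y/Y-1|\le0.05,\ |s|\le2\}$.

We call $\{0.95Y_-\le y\le1.05Y_+,\ |s|\le2\}$ a *model strip* if the following hold on it, for constants $c,h_0,\kappa,B,C,D\ge0$ and real exponents $p\notin\{0,1\}$ and $\nu$.

- **(M1)** $\Phi=\psi(s)+b(s)y+G(y,s)$, where $|G_y|\approx cy^{p-1}$, $|G_{yy}|\approx cy^{p-2}$, and $|\partial_y^i\partial_s^jG|\lesssim cy^{p-i}$ for $i+j\le100$.
- **(M2)** $|H|\approx h_0y^\nu$ and $y|\partial_yH|\lesssim|H|$.
- **(M3)** $|\alpha''|\approx\kappa$, $|b'|\approx B$, $|b''|\lesssim B$ and $|\psi''-b\alpha''|\approx C$. If $\kappa>0$, then $d:=\psi''/\alpha''$ satisfies $|d'|\approx D$.

Our bounds depend on $p,\nu,q,r$ and the implicit constants above. They do not depend on $c,h_0,\kappa,B,C,D$ or $Y_\pm$. Put $\Lambda_Y=cY^p$ and $H_Y=h_0Y^\nu$. If $\kappa>0$, then
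$$|d-b|\approx C/\kappa,\qquad B\lesssim D+C/\kappa,\qquad D\lesssim B+C/\kappa.\tag{4}$$

Fix smooth cutoffs $0\le\chi,\zeta\le1$. Let $\chi$ be supported in $[0.98,1.02]$ and equal $1$ on $[0.99,1.01]$. Let $\zeta$ be supported in $[-1,1]$ and equal $1$ on $[-\frac12,\frac12]$. A *model weight* is $\sum_Yw_Y\chi(y/Y)\zeta(s)$ with $w_Y\ge0$.

For invertible affine $T$, both $\mathbf S$ and $\mathbf K$ are invariant under
$$(\phi,w)\mapsto(\phi\circ T,\ |\det T|^\theta\, w\circ T).\tag{5}$$
Also, $\mathbf S$ is monotone and subadditive in $w$.

**Proposition 6.** Let $(\phi,w)$ range over a definable family. Then $\mathbf S(\phi,w)$ is at most a constant times the supremum of $\mathbf S$ over a collection of model strips with model weights. Each strip is obtained from a piece of $(\phi,w)$ by (5), and the transformed weight is $\approx w_Y$ on layer $Y$. The implicit constants are uniform, and $(p,\nu)$ lies in a fixed finite set. The same strips serve for any fixed positive power of $w$.

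We use cell decomposition, definable choice and uniform finiteness [DM]. We also use the following result of van den Dries and Speissegger [DS]; see [LR] for $\mathbb R_{\rm an}^{\mathbb R}$.

**Preparation theorem.** Given finitely many definable functions $f_i(\omega,\tau)$ on $\mathbb R^n\times\mathbb R$, there is a finite partition into definable cells on each of which
$$f_i=c_i(\omega)\,|\tau-\alpha(\omega)|^{p_i}\,u_i(\omega,\tau),\qquad \tfrac12\le u_i\le2.$$
Here $\alpha,c_i,u_i$ are definable, the $p_i$ are constants, and the graph of $\alpha$ misses the cell.

We record three consequences, all uniform in definable families. The letter $Z$ denotes a nonempty set of $O(1)$ real numbers, enlarged as needed, and $\Delta(s)=\operatorname{dist}(s,Z)$.

**(a)** *For definable $f(s)$ and fixed $N$, we have $|f^{(j)}|\lesssim|f|\Delta^{-j}$ off $Z$ for $j\le N$.*

Prepare $f,\dots,f^{(N)}$ together, and put the centres, cell endpoints and nonsmooth points in $Z$. Within distance $\Delta(s)/2$ of $s$, each derivative has constant sign and comparable size. Integration gives $\Delta|f^{(j+1)}|\lesssim|f^{(j)}|$.

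**(b)** *If $f$ is definable and $y|f'(y)|\approx1$ on $(y_0,y_1)\subset(0,\infty)$, then $y_1/y_0\lesssim1$.*

Otherwise, for each $T>1$, choose definably a member of the family and points $y,Ty$ in its interval. Then $|f(Ty)-f(y)|\approx\log T$ is a definable function of $T$. Its inverse grows exponentially, contradicting polynomial boundedness.

**(c)** *Let $u$ be definable and $C^1$ on an open region $0\le y_0(s)<y<y_1(s)$. If $|u|+y|u_y|\le\mu(s)$ with $\mu$ locally bounded, then $|u_s|\lesssim\mu/\Delta$.*

We follow a device of Pila and Wilkie [PW]. Let $S(s)=\sup_y|u_s|$. Choose definably $y_R(s)$ with $|u_s(y_R(s),s)|\ge\min(R,S(s)/2)$. Apply (a) to $y_R$ and to $u(y_R(s),s)$. The chain rule gives
$$\min(R,S/2)\lesssim\mu/\operatorname{dist}(s,Z_R),\qquad \#Z_R=O(1).$$
Letting $R\to\infty$ shows that $\{S=\infty\}$ contains no interval, so it has $O(1)$ points. Remove them and repeat the argument with $R=\infty$.

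*Proof of Proposition 6.* Discard the definable null set where $\phi$ is not locally $C^{103}$. Prepare $w$, $H$, $\partial_1H$ and $\partial_1^i\phi$ ($2\le i\le101$) in the variable $\xi_1$. Up to null sets and reflections, we get $O(1)$ regions
$$s\in J,\qquad 0\le y_0(s)<y=\xi_1-\alpha(s)<y_1(s)\le\infty.$$
On each, every prepared function is comparable to a function of $s$ times a power of $y$.

Call a region *long* if $y_1\ge4y_0$, and call $\{1.5y_0\le y\le y_1/1.5\}$ its *core*. After subdividing $J$, what is not covered by cores consists of $O(1)$ regions with bounded fibres. Along these fibres every prepared function has constant size. Use each such region twice, taking either boundary curve as the new $\alpha$, with $y_0=0$ and all exponents zero. The two resulting cores cover it. So it suffices to treat the core of one long region.

Write $|\phi_{11}|\approx c(s)y^{p-2}$, with $p=2$ where $c=0$. Integrating along intervals of length $\approx y$, as in (a), gives
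$$|\partial_y^i\phi_{11}|\lesssim cy^{p-2-i},\qquad y|\partial_yH|\lesssim|H|.$$

If $p=1$, then (b) applied to $\phi_1/c$ gives $y_1/y_0\lesssim1$. We may then change $c$ and take $p=2$. So assume $p\ne1$, and let $b(s)$ be the limit of $\Phi_y$ at the end of the fibre where $y^{p-1}$ is smaller. Then $|\Phi_y-b|\lesssim cy^{p-1}$, with comparability for $1.1y_0\le y\le y_1/1.1$.

If $p=0$, then (b) applied to $(\Phi-by)/c$ again lets us restart with $p=2$. So assume $p\ne0$, and let $\psi(s)$ be the limit of $\Phi-by$ at the end where $y^p$ is smaller. Put $G=\Phi-\psi-by$. Then $|\partial_y^iG|\lesssim cy^{p-i}$, and induction on $j$ using (c) gives
$$|\partial_y^i\partial_s^jG|\lesssim c(s)\,y^{p-i}\Delta(s)^{-j}\qquad(i+j\le100).$$

Apply (a) to $y_0$, to $y_1$ if it is finite, to the prepared coefficients, and to $\alpha''$, $b'$, $\psi''-b\alpha''$ and $d'$. Put the finite endpoints of $J$ in $Z$. Partition $J\setminus Z$ into intervals $I$ with $|I|\approx\epsilon\operatorname{dist}(I,Z)$. On $4I$, each of these functions vanishes identically or varies by a factor $1+O(\epsilon)$.

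The intervals form $O(1)$ lacunary families. Let $f_I$ be a smooth frequency projection in $\xi_2$ whose multiplier equals $1$ on $I$ and is supported in $2I$. Since $1<q',r'\le2$, the Littlewood–Paley and Minkowski inequalities give $\sum_I\|f_I\|^2\lesssim\|f\|^2$ in $L^{q'}_tL^{r'}_x$. So it suffices to treat one $I$, which we rescale to $[-\frac12,\frac12]$.

The core over $I$ is covered by sets $0.99Y\le y\le1.01Y$ that meet it, with $Y$ in $O(1)$ progressions of ratio 2. By monotone convergence we may take these progressions finite. Each then defines a model strip. ∎

## 4. The estimate on a model strip

Call a parallelogram $P=T([-1,1]^2)$ *$\delta$-flat* if $|\nabla^2(\phi\circ T)|\le\delta$ on $[-1,1]^2$.

**Proposition 7.** A model strip with a model weight has $\mathbf S\lesssim K$ provided the following two tests hold.

**(T1)** $w_Y|P|^\theta\le K\delta^{2/q}$ for every $\delta$-flat parallelogram $P$ in layer $Y$.

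**(T2)** (Required only if $r\ge6$ and $\kappa>0$.) For $0<\lambda\le1$ and $\delta\ge\kappa D\lambda^3$,
$$\sum_{Y\le\kappa\lambda^2,\ \ \Lambda_Y+CY/\kappa\le\delta}w_YY\lambda\le K(\kappa\lambda^3)^{2/r}\delta^{2/q}.$$

*Proof.* Put $m_Y=\chi(y/Y)\zeta(s)e^{i\phi}$. We shall prove
$$\Big\|\sum_Yw_Ym_Y\Big\|_M\lesssim K.\tag{6}$$
The phase $t\phi$ gives a model strip with the same implicit constants, and it satisfies the tests with $K|t|^{-2/q}$. Hence (6), $TT^*$ and the Hardy–Littlewood–Sobolev inequality in $t$ prove the proposition.

Normalize $K=1$. We often use that a sum over $Y$ of a fixed nonzero power of $Y$ is comparable to its largest term.

### Step 1. A flat parallelogram in each layer

Let $L\le1$ and $\kappa L^2\le Y$. On layer $Y$, the entries of $\nabla^2\phi$ in the frame $(Y,0)$, $L(\alpha'(s),1)$ satisfy
$$\begin{gathered}Y^2|\Phi_{yy}|\lesssim\Lambda_Y,\qquad YL|\Phi_{ys}|\lesssim\Lambda_Y+BYL,\\ L^2|\Phi_{ss}-\alpha''\Phi_y|\lesssim\Lambda_Y+BYL+CL^2.\end{gathered}\tag{7}$$
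Take
$$L=L_Y:=\min\{1,\ (BY)^{-1},\ C^{-1/2},\ (Y/\kappa)^{1/2}\}.$$
For $|s|\le L$ we have $L|\alpha'(s)-\alpha'(0)|\lesssim Y$. Consider the parallelogram centred at $(y,s)=(Y,0)$ and spanned by $\epsilon$ times the frame there. It lies in the layer and is $O(1+\Lambda_Y)$-flat. By (T1),
$$w_Y(YL_Y)^\theta\lesssim1+\Lambda_Y.\tag{8}$$

### Step 2. A single thin multiplier

Let $\tilde n(x_1,s)$ denote the Fourier transform of $n$ in $\xi_1$. Call $n$ *thin at scale $Y$* if
$$\tilde n=Ye^{i(\psi(s)-x_1\alpha(s))}a(z,s),\qquad z=Y(x_1-b(s)),\tag{9}$$
where $a$ is supported in $|s|\le1$ and its derivatives of order at most 2 are $O((1+|z|)^{-10})$. We claim that then
$$w_Y\|n\|_M\lesssim1+\Lambda_Y.\tag{10}$$

Taking absolute values gives
$$\|n\|_\infty\lesssim1,\qquad\|\hat n\|_\infty\lesssim Y\min\{1,(BY)^{-1}\}.\tag{11}$$
In $\hat n(x)=\int\tilde n\,e^{-ix_2s}ds$, the amplitude $a$ has total variation $O(1)$ in $s$, because $b$ is monotone. The second derivative of the phase is
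$$(\psi''-b\alpha'')-\alpha''z/Y,\qquad\text{which equals }\alpha''(d(s)-x_1)\text{ if }\kappa>0.\tag{12}$$

Put $z_Y=CY/\kappa$. If $z_Y\ge1$, define $n^\flat$ by multiplying $a$ by $\zeta(z/(\epsilon z_Y))$. If $z_Y<1$, put $n^\flat=0$. If $\kappa=0$, put $z_Y=\infty$ and $n^\flat=n$.

For $n^\flat$, the quantity (12) has size $C$. Van der Corput's lemma and (11) give
$$\|\widehat{n^\flat}\|_\infty\lesssim YL_Y.\tag{13}$$
By (2) and (8), $n^\flat$ satisfies (10).

To treat $n-n^\flat$, assume $\kappa>0$ and define
$$F(V)=V^{1-\theta}\min\{1,V/D,(\kappa V)^{-1/2}\}^\theta,$$
$$\lambda_*=\min\{1,(\kappa D)^{-1/3}\},\qquad U_*=(\kappa\lambda_*^2)^{-1}.$$
For $V\le U_*$, the function $F(V)/V^{1-\theta}$ is nondecreasing. For $V\ge U_*$, we have $F(V)=\kappa^{-\theta/2}V^{1-3\theta/2}$. Also $F(U_*)=\lambda_*(\kappa\lambda_*^3)^{-2/r}$.

We first show that, whenever $U\ge1/Y+C/\kappa$,
$$w_YY\sup_{V\le U}F(V)\lesssim(1+\Lambda_Y)(YU)^2.\tag{14}$$
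By (4), $\min\{1,U/D,(\kappa U)^{-1/2}\}\lesssim YU\,L_Y$. So (8) gives $w_YYF(U)\lesssim(1+\Lambda_Y)YU$. This proves (14) if $\theta\le2/3$ or $U\le U_*$.

Otherwise the supremum is $F(U_*)$. If $YU_*\ge1$, use $F(U_*)\le(U/U_*)F(U)\le YU\,F(U)$. If $YU_*<1$, use (T2) with $\lambda=\lambda_*$ and $\delta=1+\Lambda_Y+YU$. This proves (14).

Split the amplitude of $n-n^\flat$ smoothly into pieces with $1+|z|\approx2^j\gtrsim1+z_Y$. The $j$th piece $n_j$ is supported in $|x_1-d(s)|\le U_j$, where we may take $U_j\approx2^j/Y$ and $U_j\ge1/Y+C/\kappa$. Its amplitude has supremum and total variation $O(2^{-9j})$.

Split further by the sharp cutoffs $V/2<|x_1-d(s)|\le V$, for $V=U_j,U_j/2,\dots$. Each resulting multiplier is $O(2^{-9j}YV)$. For fixed $x_1$, the cutoff confines $s$ to at most two intervals of length $O(\min\{1,V/D\})$. On these, (12) has size $\kappa V$. By van der Corput's lemma and (2), the piece has norm $O(2^{-9j}YF(V))$. Summing geometric series gives
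$$\|n_j\|_M\lesssim2^{-9j}Y\sup_{V\le U_j}F(V),\tag{15}$$
unless $\theta=2/3$ and $U_j>U_*$.

In that remaining case, integration by parts in $z$ gives $|n_j|\lesssim2^{-9j}(1+|y|/Y)^{-2}1_{|s|\le1}$. Since $F(U_*)=\kappa^{-1/3}$, (2) and Lemma 4 give (15) again.

Combining (14) and (15),
$$w_Y\|n-n^\flat\|_M\lesssim\frac{1+\Lambda_Y}{1+z_Y}.\tag{16}$$
This proves (10).

### Step 3. The layers with $\Lambda_Y\le1$

Every $m_Y$ has the form (9), with
$$a_Y(z,s)=\zeta(s)\int\chi(\eta)e^{i(G(Y\eta,s)-z\eta)}d\eta.\tag{17}$$
If $\Lambda_Y\le1$, then $m_Y$ is thin. Put $v_Y=YL_Y$, so that $w_Y\lesssim v_Y^{-\theta}$ by (8). Assign each such layer to the first of the following cases that applies.

**Case 1: $L_Y=1$.** Here $v_Y=Y$. By (11), Lemma 5 applies.

**Case 2: $L=L_Y=(BY)^{-1}$.** Here $v_Y=1/B$, so Lemma 5 requires $\sum|\hat m_Y(x)|\lesssim1/B$.

If $x_1\notin b([-\frac32,\frac32])$, then $|z|\gtrsim1/L$ on the support. Hence $|\hat m_Y(x)|\lesssim L/B$, which sums.

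Otherwise write $x_1=b(s_0)$ and substitute $s=s_0+L\tau$. Then $|z|\approx|\tau|$ and $z=-\beta\tau+O(L\tau^2)$, where $\beta=b'(s_0)/B$. By (12), the phase is
$$\text{const}+\omega L\tau+O\big((CL^2+\kappa L^2/Y)(1+|\tau|)^3\big),$$
with $\omega$ independent of $Y$. Replace the amplitude by $a_Y(-\beta\tau,s_0)$ and the phase by its linear part, and integrate over $\tau\in\mathbb R$. Fourier inversion in (17) gives
$$B|\hat m_Y(x)|\lesssim\chi(-\omega L/\beta)+L+CL^2+\kappa L^2/Y.$$
The first term is nonzero for at most one $Y$. Each of the others is at most 1 and is a constant times a negative power of $Y$. So the sum is bounded.

**Case 3: $L_Y=C^{-1/2}$.** Here $z_Y\ge1$, so the terms $w_Y(m_Y-m_Y^\flat)$ sum by (16). Also $|m_Y^\flat|\le|m_Y|+O(1/z_Y)$, so $\sum|m_Y^\flat|\lesssim1$. Since $v_Y=YC^{-1/2}$, (13) and Lemma 5 bound $\sum w_Ym_Y^\flat$.

**Case 4: $L_Y=(Y/\kappa)^{1/2}$.** Here $z_Y<1$. If $\theta<2/3$, then (8) gives
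$$\sum w_Y|m_Y|\lesssim\kappa^{\theta/2}|y|^{-3\theta/2}1_{|s|\le1},$$
and we apply (2) and Lemma 4.

If $\theta\ge2/3$, then (15) gives $\|m_Y\|_M\lesssim YF(U_*)$. The layers with $Y\le\kappa\lambda_*^2$ therefore sum by (T2) with $\delta=2$. By (4), $\kappa DL_Y^3\lesssim BYL_Y+z_Y\lesssim1$, so every layer in this case has $Y\lesssim\kappa\lambda_*^2$. Only $O(1)$ layers remain, and (10) handles them.

### Step 4. The layers with $\Lambda=\Lambda_Y>1$

Put $u=z/\Lambda$. The phase in (17) is $\Lambda(g(\eta,s)-u\eta)$, where $g$ has bounded derivatives and $|g_{\eta\eta}|\approx1$. Let $\eta_*(u,s)\in[0.95,1.05]$ be its critical point, when there is one.

Let $\chi_1$ be a smooth cutoff supported in $[0.96,1.04]$ and equal to $1$ on $[0.97,1.03]$. Define $n_Y$ by multiplying $a_Y$ by $\chi_1(\eta_*)$, extended by zero.

By nonstationary phase, $\Lambda^2(m_Y-n_Y)$ is thin. By (10), $w_Y\|m_Y-n_Y\|_M\lesssim1/\Lambda_Y$, which sums because $p\ne0$. For the same reason $\sum|n_Y|\lesssim1$. It remains to apply Lemma 5 to the $n_Y$.

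Put
$$A=\Lambda/Y^2,\qquad Q=H_Y/A,\qquad l=\min\{1,\Lambda/(BY)\},\qquad L=\min\{l,Q^{-1/2}\},$$
$$v_Y=A^{-1/2}L=\min\{A^{-1/2},\ \Lambda^{1/2}/B,\ H_Y^{-1/2}\}.$$

*The kernel bound.* Let $\xi_1^*(x_1,s)$ solve $\phi_1(\xi_1^*,s)=x_1$, and put $\Psi=\phi(\xi_1^*,s)-x_1\xi_1^*$. Then $\Psi_{x_1}=-\xi_1^*$ and $\Psi_{ss}=H/\phi_{11}$. Stationary phase gives
$$\hat n_Y(x)=A^{-1/2}\int e^{i(\Psi(x_1,s)-x_2s)}g_Y(u,s)\,ds,\qquad\|g_Y\|_{C^1}\lesssim1.$$
Here $g_Y$ is supported where $|s|\le1$ and $\eta_*\in[0.96,1.04]$.

For fixed $x_1$, the support lies in an interval of length $O(l)$, and the amplitude has total variation $O(1)$. Also $|d\eta_*/ds|\lesssim1/l$. So the critical point stays in the layer throughout the $\epsilon l$-neighbourhood of the support, and there $|\Psi_{ss}|\approx Q$. Van der Corput's lemma gives $\|\hat n_Y\|_\infty\lesssim v_Y$.

*The bound on $w_Y$.* Put $\mu=-\phi_{12}/\phi_{11}=\alpha'-\Phi_{ys}/\Phi_{yy}$. In the frame $(A^{-1/2},0)$, $L(\mu,1)$, the matrix $\nabla^2\phi$ is diagonal and bounded.

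Consider the level curve $\xi_1=\xi_1^*(s)$ of $\phi_1$ through the centre of the layer. Its slope is $\mu$. By (M1) and (M2),
$$|\partial_s^2\xi_1^*|=|\phi_{11}^{-1}\partial_1(H/\phi_{11})|\lesssim\frac Q{AY}\le\frac{A^{-1/2}}{L^2},\qquad|\partial_1\mu|\lesssim\frac1l .$$
Let $P$ be the parallelogram centred at the centre of the layer and spanned by $\epsilon$ times the frame there. It lies within horizontal distance $O(\epsilon A^{-1/2})$ of the curve. Since $A^{-1/2}\le Y$, it lies in the layer. On $P$, the function $\mu$ varies by $O(A^{-1/2}/L)$. Thus $P$ is $O(1)$-flat, and (T1) gives $w_Y\lesssim v_Y^{-\theta}$.

*The second condition in (3).* Fix a large constant $R$. If $\Lambda/Y\ge RB$, then $|x_1-b(0)|\approx cY^{p-1}$ on the support of $\hat n_Y$. These supports have bounded overlap because $p\ne1$. For the same reason, only $O(1)$ layers have $B/R<\Lambda/Y<RB$.

For the layers with $\Lambda/Y\le B/R$ we have $v_Y=\min\{\Lambda_Y^{1/2}/B,H_Y^{-1/2}\}$. Each dyadic size of $v_Y$ occurs $O(1)$ times, with one exception: when $\nu=0$, all layers with $Ql^2=h_0\Lambda_Y/B^2\ge1$ have $v_Y=h_0^{-1/2}$.

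On the $(y,s)$-rectangle spanned by these exceptional layers, $\Phi_y$ is strictly monotone in each variable. Hence $\{\Phi_y=x_1\}$ is a graph over a single $s$-interval, on which $\Psi_s$ is strictly monotone. So $\Psi_s-x_2$ vanishes in at most one layer. In every other layer it has no zero within $\epsilon l$ of the support, so it has size $\gtrsim Ql$ on the support. The first derivative test gives
$$|\hat n_Y(x)|\lesssim A^{-1/2}(Ql)^{-1}=h_0^{-1/2}\,(h_0\Lambda_Y/B^2)^{-1/2}.$$
These bounds sum to $O(h_0^{-1/2})$. Thus (3) holds, and Lemma 5 completes the proof of (6). ∎

## 5. Proofs of Theorems 1 and 2

*Proof of Theorem 1.* By Propositions 6 and 7, it suffices to verify the tests with $K\lesssim\mathbf K$. Test (T1) follows from Taylor's formula.

For (T2), take the parts with $|s|\le\lambda$ of the layers in the sum. They lie in one parallelogram of area $O(\kappa\lambda^3)$. On them,
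$$\phi-d(0)\xi_1=[\psi(s)-d(0)\alpha(s)]+(b(s)-d(0))y+G.$$
The bracket has second derivative $\alpha''(d(s)-d(0))=O(\kappa D\lambda)$. The other terms are $O(CY/\kappa+D\lambda Y+\Lambda_Y)=O(\delta)$. So $\phi$ is within $O(\delta)$ of a single affine function on all these sets. The definition of $\mathbf K$ now gives (T2). ∎

*Proof of Theorem 2.* Here $\theta=2\sigma=2/q$. So (5) takes $|H|^\sigma$ to the corresponding weight for $\phi\circ T$, and we may take $w_Y=H_Y^\sigma$.

On a $\delta$-flat parallelogram, $|H||P|^2\lesssim\delta^2$. This is (T1) with $K\lesssim1$, and it finishes the proof for $\sigma<1/3$.

For $\sigma=1/3$, test (T2) reads
$$\sum(H_YY^3/\kappa)^{1/3}\lesssim\delta^{2/3}.$$
For each layer in this sum put $L=(Y/\kappa)^{1/2}\le\lambda$. Then $\Lambda_Y+CL^2\le\delta$, and (4) gives $BYL\lesssim\kappa D\lambda^3+CY/\kappa\lesssim\delta$. Taking the determinant in (7),
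$$H_YY^3/\kappa\lesssim\delta\,\big(\Lambda_Y+BY^{3/2}\kappa^{-1/2}\big).$$
Both terms in parentheses are $O(\delta)$, and each is a constant times a nonzero power of $Y$. Summing cube roots proves (T2). ∎

**Remark (Palle's smooth phases).** Let $\phi$ be as in [P2, Theorem 1.1]. By [P2, §2], one may localize near a point $v\neq0$ and assume $v_2>0$. The case $H(v)\ne0$ is classical, so let $H(v)=0$.

Write $\phi=s^ag(\xi_1s^{-\gamma})$, $z_0=v_1v_2^{-\gamma}$ and $\alpha=z_0s^\gamma$. By [P2, §3.2], $g''$ has finite order at $z_0$. Take $\psi=\Phi(0,s)$ and $b=\Phi_y(0,s)$. Then $G$ and $H$ are powers of $y$ times nonvanishing smooth functions, and the functions in (M3) are multiples of powers of $s$. So both sides of the curve are exhausted by model strips, and the proof of Theorem 2 applies.

Suppose also (LA), and let $\sigma<1/2$. If $\kappa>0$ and $C=0$, then $H(v)=0$ forces $b'\equiv0$. This is Palle's normal form (vi), which (LA) excludes. So either $\kappa=0$, and (T2) is not needed, or $C>0$. In the latter case the left side of (T2) is
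$$\lesssim\lambda\min\{\lambda^2,\delta\}\le\lambda^{3(1-\theta)}\delta^\theta.$$
Thus Proposition 7 recovers all of [P2, Theorem 1.1].

## 6. Proof of Theorem 3

Put $\tau=2/r$ and $\gamma=2/q$.

**Necessity.** The set $\{0<s<\rho,\ |\xi_1-\alpha(s)|<\rho^a\}$ has measure $\approx\rho^{1+a}$, and $|\phi|\lesssim\rho^{e_\alpha(a)}$ on it. It lies in a parallelogram of area $O(\rho^{1+m})$, or $O(\rho^{1+a})$ if $\alpha=0$. Letting $\rho\to0$ in $\mathbf K<\infty$ gives (N2) and (N1).

From now on assume (N1). Then $\tau+\gamma\le1$ and $\gamma h_{\rm lin}\le1$.

**Puiseux arcs.** By the Newton–Puiseux theorem, $\phi$ is a unit times $s^{k_0}\prod_i(\xi_1-r_i(s))$. Hence
$$e_\alpha(a)=k_0+\sum_i\min\{a,\operatorname{ord}(r_i-\alpha)\}.\tag{18}$$
Let $\alpha$ be a real convergent Puiseux series of order $m>1$. Let $a_1\le\infty$ be its first noninteger exponent.

If $a_1<\infty$, the conjugation $s\mapsto e^{2\pi i}s$ takes the roots with $\operatorname{ord}(r_i-\alpha)>a_1$ to a disjoint set of roots of order greater than 1. Therefore the right derivative satisfies
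$$e_\alpha'(a_1+)\le e_0(1)/2\le h_{\rm lin}.\tag{19}$$
So (N1) and (N2) for polynomials imply (N2) for $\alpha$. At $a=m$ it follows from (N1). For $m<a\le a_1$, truncate $\alpha$ to a polynomial. Beyond $a_1$, use (19) and concavity.

**Sufficiency.** Cover a neighbourhood of $0$ by four sectors of the form $|\xi_1|\le s$. Apply the construction of Proposition 6 to each, in the structure $\mathbb R_{\rm an}$ of globally subanalytic sets, with $0\in Z$.

After shrinking the neighbourhood, the strips lie over intervals of length $\approx\rho$ at $s\approx\rho$, with $\rho$ small. The functions $\alpha,\psi,b$ come from a finite list of convergent Puiseux series, with $\alpha,b=O(s)$ and $\psi=O(s^2)$. We verify the two tests.

For (T1), it suffices by (N1) to show $|P|^{h_{\rm lin}}\lesssim\delta$ for $\delta$-flat $P$ near $0$. We may assume that $P$ is a rectangle with sides $l_1,l_2\le1$.

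In every orthonormal frame, $(h_{\rm lin},h_{\rm lin})$ dominates a convex combination of indices $(i,j)$ of nonzero Taylor coefficients, and these have $i+j\ge2$. The set of frames is compact. So we can choose these indices bounded, with the corresponding derivatives bounded below on a fixed neighbourhood of $0$. Finite differences give $l_1^il_2^j\lesssim\delta$, and a geometric mean proves the claim.

For (T2), we have $\tau\le1/3$ and $\kappa>0$. After a shear, $\alpha$ has order $m>1$, and $\kappa\approx\rho^m$. The sum is dominated by its largest $Y$, so we must prove
$$\rho Y\lambda\lesssim(\rho^{1+m}\lambda^3)^\tau\delta^\gamma,\qquad\text{where }Y\lesssim\rho^m\lambda^2.\tag{20}$$
Let $n\in[2,\infty]$ be the order of $\psi$, so that $|d|\approx\rho^{n-m}$. If $n\le m$, then $C/\kappa\approx|d-b|\gtrsim1$, so $Y\lesssim\delta$. Then (20) follows from $\tau+\gamma\le1$.

Suppose $n>m$, so that $\kappa D\approx\rho^n$. Write $Y\approx\rho^a$ with $a\ge m$. Define $\tilde e$ in the same way as $e=e_\alpha$, but for the series
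$$W=\Phi-\psi-dy=(b-d)y+G.$$
We have $|W|\lesssim\delta$ on the layer. Unless $W\equiv0$, its terms of sufficiently high degree in $y$ are negligible, because $Y\lesssim\rho$. Equivalence of norms on polynomials of bounded degree then gives $\delta\gtrsim\rho^{\tilde e(a)}$. Thus
$$\delta\gtrsim\rho^{\tilde e(a)}+\rho^n\lambda^3,\qquad e\ge\min\{n,\tilde e\}\ \text{ on }[m,\infty).$$
There are three cases.

1. If $\tilde e(a)\le n$, then $\delta\gtrsim\rho^{e(a)}$. So (20) follows from (N2) and $\tau\le1/3$.

2. If $\tilde e(m)\ge n$, then $e(m)\ge n$, so $\gamma n\le(1-\tau)(1+m)$. Hence $(\rho^{1+m}\lambda^3)^{1-\tau}\le(\rho^n\lambda^3)^\gamma$, which gives (20).

3. Otherwise $\tilde e(a_0)=n$ for some $a_0\in(m,a)$. Let $j\ge1$ be the right slope of $\tilde e$ at $a_0$, and put $\mu=\max\{\lambda^3,\rho^{j(a-a_0)}\}\le1$. Concavity gives $\delta\gtrsim\rho^n\mu$. The ratio of the two sides of (20) is therefore
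$$\lesssim\rho^{1+a_0-\tau(1+m)-\gamma n}\ \mu^{1/j+1/3-\tau-\gamma}.$$

In the third case the exponent of $\rho$ is nonnegative by (N2), since $e(a_0)\ge n$. It remains to check that $\gamma\le1/j+1/3-\tau$. This is clear if $j=1$. If $j\ge2$, the monomial $s^{n-ja_0}y^j$ occurs in $\Phi$ itself, so $n\ge ja_0$ and $e(a_0)=n$.

- If $m\ge2$, then $n\ge4$, and (N2) gives $\gamma\le(1+a_0-3\tau)/n\le1/j+(1-3\tau)/3$.
- If $1<m<2$, then $j\le e'(m+)\le h_{\rm lin}$ by (19), so $\gamma\le1/j$.

This proves (20), and hence sufficiency.

**Reduction to the principal root jet.** Let $h$ be the height of $\phi$, the supremum of its Newton distances over smooth coordinates. Then $e_\alpha(a)\le h(1+a)$ for every analytic arc. If $h=h_{\rm lin}$, (N2) therefore follows from (N1).

Otherwise, the principal root jet $\alpha_*$ defines adapted coordinates (see [IM, P1]), so $\sup_{a\ge1}e_{\alpha_*}(a)/(1+a)=h$. Assume (N1), and (N2) for $\alpha_*$. Together they give $\gamma h\le1$.

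For $a\ge1$, the number $e_\alpha(a)$ depends only on the curve. Given another analytic arc $\alpha$, write both arcs as graphs in common linear coordinates, and put $a_2=\operatorname{ord}(\alpha-\alpha_*)\ge1$. Then $e_\alpha=e_{\alpha_*}$ on $[1,a_2]$. By (18), their right slopes $j,j_*$ at $a_2$ satisfy
$$a_2(j+j_*)\le e_\alpha(a_2)\le2ha_2.$$
If $j>h$, then $j_*<h$, and $e_\alpha(a)<h(1+a)$ on $[1,a_2]$. This would give $\sup e_{\alpha_*}(a)/(1+a)<h$, a contradiction. So $j\le h$.

Now (N2) holds for $\alpha$ on $[m,\max\{m,a_2\}]$: use (N1) if $a_2\le m$, and (N2) for $\alpha_*$ otherwise. It persists for larger $a$ because $\gamma j\le1$. ∎
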